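# The singular σ_k-Yamabe problem with an arbitrary finite singular set

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $2\le k<n/2$, and let $\Lambda$ be a nonempty finite subset of a closed connected $n$-manifold $(M,g)$. We prove that $M\setminus\Lambda$ carries a complete $k$-admissible conformal metric of constant $\sigma_k$-curvature with Delaunay ends if and only if $[g]$ contains a $k$-admissible metric and $(M,[g],\Lambda)$ is not the round sphere with one point. We assume nothing about the Weyl tensor, and we need no smooth solution on $M$.

## 1. Introduction

Throughout, $(M^n,g)$ is smooth, closed and connected, $\Lambda\subset M$ is finite and nonempty, and $2\le k<n/2$. In particular $n\ge5$. Let $A_g$ be the Schouten tensor and $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. A metric is *admissible* if $g^{-1}A_g\in\Gamma_k$. Put
$$S(A)=\sigma_k(A)/\sigma_k(\tfrac12I),\qquad S(g)=S(g^{-1}A_g),$$
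so that the unit sphere $(\mathbb S^n,g_S)$ has $S=1$.

A *Delaunay solution* is a nonconstant periodic function $u_0(t)$ such that $e^{2u_0}(dt^2+g_{\mathbb S^{n-1}})$ is admissible with $S=1$; see [CHY]. Its *necksize* is $\min e^{u_0}$. Let $r$ be the distance to $p$. The metric $e^{2u}r^{-2}g$ has a *Delaunay end* at $p$ if, for some Delaunay solution $u_0$, the difference $u-u_0(t)$ and all its cylindrical derivatives decay exponentially in $t=-\log r$. Such an end is complete.

### Previous results

To my knowledge, the best existence results for $k\ge2$ are the following.

- Silva Santos [SS2] attaches Delaunay ends when $k=2$, under two hypotheses. The class $[g]$ must contain a *nondegenerate* admissible metric $g_0$ with $S(g_0)=1$, meaning that $w\mapsto S(e^{2w}g_0)$ has invertible linearization at $0$. The Weyl tensor must satisfy $\nabla^jW=0$ on $\Lambda$ for $j\le[(n-4)/2]$.
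- Mazzieri and Ndiaye [MN] treat all $k<n/2$ on the round sphere, when $\Lambda$ is invariant under an orthogonal map without eigenvalue $1$. Mazzieri and Segatti [MS] construct locally conformally flat connected sums of Delaunay metrics.

Espinal and González [EG] treat singular sets of positive dimension for $k=2$, also under a nondegeneracy assumption.

The semilinear case $k=1$ was settled in 2026, after work including [Sc, MP, By, SS1]. Chen and Ma [CM] treat every positive conformal class when $|\Lambda|\ge2$. Han, Jiang, Wang, Xiong and Zhang treat every nonround positive class and every $\Lambda$ (announced in [HJWXZ]; see the account in [Kö]).

### New results

**Theorem 1.** *The following are equivalent.*

*(a) There is an admissible metric on $M\setminus\Lambda$, conformal to $g$, with $S=1$ and a Delaunay end at each point of $\Lambda$.*

*(b) The class $[g]$ contains an admissible metric, and $|\Lambda|\ge2$ if $(M,g)$ is conformal to the round sphere.*

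*If (b) holds, there are such metrics with arbitrarily small necksizes.*

**Theorem 2.** *Let $g_0\in[g]$ be a nondegenerate admissible metric with $S(g_0)=1$. For every $\Lambda$ and every small $\mu>0$ there is a metric $g_\mu$ as in (a), and $g_\mu\to g_0$ in $C^\infty_{\rm loc}(M\setminus\Lambda)$ as $\mu\to0$.*

Theorem 2 is the main theorem of [SS2] with the Weyl hypothesis removed and with $k=2$ replaced by every $2\le k<n/2$. Theorem 1 also removes nondegeneracy, and even the existence of $g_0$. As far as I know, the existence of $g_0$ is open in general for $3\le k<n/2$.

### Method

Following Schoen [Sc], we place a chain of spheres at each point of $\Lambda$ and balance them. For Theorem 1 the conformal factor is small away from $\Lambda$, as in [By, CM]. We also use that the leading homogeneous term of the metric contributes with a definite sign, as it does for $k=1$ in [Br, CM].

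For $k\ge2$ the equation degenerates away from the spheres. The limiting object there is a nonlinear Green function [LN, DL], which is only known to be $C^{1,1}$. Two observations let us avoid both its expansion and uniform ellipticity.

1. For the right power of the conformal factor, the operator is superadditive (Lemma 2.1). Every admissible function is then a barrier for every linearization.
2. The degenerate region acts on the first sphere through a nonnegative measure, the excess of scalar curvature over $n(n-1)$. A monotonicity formula for the Einstein tensor bounds this measure from below (Lemma 5.1).

## 2. Preliminaries

Put
$$\alpha=\frac{n-2k}{2k},\qquad q=1+\frac2\alpha,\qquad\theta=\frac1{2k}\le\alpha,\qquad\beta=2\alpha-\theta,\qquad f=S^{1/k}.$$
On $\overline\Gamma_k$ the function $f$ is continuous, monotone, concave and homogeneous of degree one. Besides standard elliptic theory we use the following results.

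**(L) Local estimates** [Ch, Theorem 1(a)]. Suppose $e^{2w}g$ is admissible in a ball and $f(g^{-1}A_{e^{2w}g})=\mathsf F(x,w)$. Then $|\nabla w|^2+|\nabla^2w|$ is bounded on the half ball, in terms of the geometry and upper bounds for $\mathsf F$ and its first two derivatives along the solution. If also $w$ is bounded and $\mathsf F\ge c>0$, the Evans–Krylov and Schauder estimates bound all derivatives.

**(C) Conformal normal coordinates** [LP, HV]. We choose $g$ in its conformal class, and coordinates $x$ at each $p\in\Lambda$, as follows. With $r=|x|$,
$$g=e^h,\qquad \operatorname{tr}h=0,\qquad h=O(r^2),$$
and $E=x\cdot\partial_x$ is orthogonal to the spheres $r=\text{const}$. (Take conformal normal coordinates of high order and divide the metric by $(\det g)^{1/n}$.) Let $D=D(p)$ be the largest integer $\le n-1$ with $h=O(r^D)$. If $D\le n-2$, the degree $D$ Taylor term $h^{(D)}$ has nonzero linearized Weyl tensor [HV, Br]. We extend $r$ to a positive function on $M\setminus\Lambda$.

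**(K) Refined Kato inequality** [BKN, CGH]. A field $W$ of algebraic Weyl tensors satisfying the second Bianchi identity obeys $|\nabla|W||^2\le\frac{n-1}{n+1}|\nabla W|^2$ where $W\neq0$.

**(M) Positive mass theorem** ([SY, BW]; see also [KWW, Theorem 1.1]). A complete asymptotically flat manifold of nonnegative scalar curvature has nonnegative mass, and the mass vanishes only for Euclidean space. We use this only for Theorem 1, at points with $D=n-1$.

**(R) Classification.** An admissible conformal metric on $\mathbb R^n$ with $S=1$ is a round metric [LL]. One on $\mathbb R^n\setminus\{0\}$ with a nonremovable singularity at $0$ is radial [Li].

For $v>0$ put $g_v=v^{2/\alpha}g$ and
$$\mathcal A[v]=v\,g^{-1}A_{g_v},\qquad \rho(v)=\sup\{t:\mathcal A[v]-tI\in\Gamma_k\}.$$
Call $v$ admissible if $\rho(v)>0$, and then put $P(v)=f(\mathcal A[v])\ge2\rho(v)$. The equation $S(g_v)=1$ reads $P(v)=v^q$.

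**Lemma 2.1.** *The operators $\rho$ and $P$ are homogeneous of degree one and superadditive. In particular, admissible functions form a convex cone, and $P'(v)\Psi\ge P(\Psi)$ for admissible $v,\Psi$.*

*Proof.* The transformation law of the Schouten tensor gives
$$\mathcal A[v]=vA_g-\frac1\alpha\nabla^2v-\frac{\mathcal B(dv)}{2k\alpha^2v},\qquad\mathcal B(\xi)=k|\xi|^2I-n\,\xi\otimes\xi.$$
The eigenvalues $|\xi|^2(k-n,k,\dots,k)$ of $\mathcal B(\xi)$ lie in $\partial\Gamma_k$. Since $\mathcal B$ is quadratic,
$$\mathcal A[v_1+v_2]-\mathcal A[v_1]-\mathcal A[v_2]=\frac{v_1v_2}{2k\alpha^2(v_1+v_2)}\,\mathcal B\Big(d\log\frac{v_1}{v_2}\Big)\in\overline\Gamma_k .$$
Convexity of $\Gamma_k$ and concavity of $f$ give superadditivity. For the last claim, differentiate $P(v+t\Psi)\ge P(v)+tP(\Psi)$ at $t=0$. ∎

The same identity shows that $P(a+b\,r^{-2\alpha})=0$ in flat space for $a,b>0$. Define the bubbles
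$$U_{\xi,\lambda}=\Big(\frac{2\lambda}{\lambda^2+|x-\xi|^2}\Big)^\alpha .$$
Since $h=O(r^2)$, for small $r$ and bounded $|\xi|/\lambda$ we have
$$\mathcal A[U_{\xi,\lambda}]=\tfrac12U_{\xi,\lambda}^q\,I+O(U_{\xi,\lambda}),\qquad\rho(r^{-\beta})\ge c\,r^{-\beta-2}.\tag{2.1}$$
For the second inequality, note that in flat space $r^{\beta+2}\mathcal A[r^{-\beta}]$ is a positive multiple of $\operatorname{diag}(-1,1,\dots,1)$. This matrix lies in $\Gamma_k$ because $k<n/2$.

## 3. Reduction to finitely many equations

We treat both theorems together.

- In **Case I** (Theorem 1) we assume (b), and $v_0$ is any admissible function on $M$.
- In **Case II** (Theorem 2), $v_0$ is defined by $g_{v_0}=g_0$.

Let $R_0$ be the constant fixed at the end of Section 4; it depends only on the tensors $h^{(D)}$. A *configuration* consists of a small $\mu>0$, an integer $N\ge2$, and, for each $p\in\Lambda$, parameters
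$$t_j\in[\mu^{4n},\mu^{\theta/n}],\qquad \zeta_j\in\mathbb R^n,\quad|\zeta_j|\le R_0\qquad(1\le j<N).$$
We suppress $p$ from the notation. Put
$$\zeta_N=0,\quad\mu_0=1,\quad\mu_1=\mu,\quad\mu_{j+1}=t_j\mu_j,\quad V_0=v_0,\quad V_j=U_{\mu_j\zeta_j,\mu_j},$$
$$\ell_j=\sqrt{\mu_j\mu_{j+1}},\qquad\epsilon_j^2=2\mu_{j+1}V_j(p)^{1/\alpha}\asymp\mu_{j+1}/\mu_j,\qquad H_j=\epsilon_j^{\,n-2k}.$$
**Constants and $o(1)$ terms are uniform in $N$, $j$ and the parameters as $\mu\to0$.** We often prove such statements along arbitrary sequences of configurations with $\mu\to0$, passing to subsequences freely.

The coordinate $y=x/\mu_j-\zeta_j$ identifies $V_j^{2/\alpha}dx^2$ with $g_S$. The *punctures* of this $j$-th sphere are $y=\infty$ and, if $j<N$, $y=-\zeta_j$. Let $Y_0=(y+\zeta_j)\cdot\partial_y$ and $Y_a=\partial_{y_a}$ for $1\le a\le n$. The functions $X_a=\frac1n\operatorname{div}_{g_S}Y_a$ form a basis of $\ker(\Delta+n)$, and $X=(X_0,\dots,X_n)$ satisfies
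$$X(\infty)=(-1,0),\qquad X(-\zeta_j)=\Big(1,\frac{2\zeta_j}{1+|\zeta_j|^2}\Big).\tag{3.1}$$
Fix a nonzero $\chi_1\ge0$ in $C_c^\infty((1,2))$ and put $Z_j=\chi_1(r/\mu_j)X$. The matrix $\int Z_j\otimes X\,dV_S$ is positive definite.

### The approximate solution

Let $K$ be large. We divide $M$ into regions.

- The *cores* are $\{\mu_j/K\le r\le K\mu_j\}$ for $1\le j<N$, and $\{r\le K\mu_N\}$.
- The *necks* are $\{K\mu_{j+1}\le r\le\mu_j/K\}$ for $1\le j<N$.
- The remainder is $M_\mu=\{r\ge K\mu\}$. In Case I we call it the *exterior*. In Case II we split it into the necks with $j=0$ and the *main core* $\{r\ge1/K\}$.

Let $\chi$ be a cutoff equal to $1$ for $r\le r_0$ and to $0$ for $r\ge2r_0$. Terms multiplied by $\chi$ are summed over $p$. Put $G=\chi r^{-\beta}+b_0v_0$. On $M_\mu$ set
$$V=\chi V_1+\mu^\alpha G\quad\text{(Case I)},\qquad V=v_0+\chi V_1+\mu^\alpha G\quad\text{(Case II)}.$$
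On the $j$-th neck, $j\ge1$, set $V=V_j+V_{j+1}$. On the $j$-th core interpolate with fixed cutoffs in $r/\mu_j$, so that $V=V_j$ on $\operatorname{supp}Z_j$. Then $V/V_j\to1$ smoothly on compact subsets of the $j$-th punctured sphere.

Choose $r_0$ small and then $b_0$ large. Lemma 2.1 and (2.1) give
$$\rho(G)\ge cr^{-2}G,\qquad\rho(V)\ge cV^q\ \text{ on }M,\qquad\rho(V)\ge cr^{-2}\mu^\alpha G\ \text{ on }M_\mu.\tag{3.2}$$
Indeed, on $M_\mu\cap\{r\le r_0\}$ the error $O(V_1)=O(\mu^\alpha r^{-2\alpha})$ is absorbed by $\mu^\alpha r^{-\beta-2}$. The cutoff errors are absorbed by $\mu^\alpha b_0\rho(v_0)$. On the necks with $j\ge1$ we have $V\to\infty$, so $O(V)=o(V^q)$.

**Lemma 3.1.** *On each neck, and on the exterior, there is an admissible $\Psi$ with*
$$cV\le\Psi\le Cr^{-\alpha},\qquad cK^2\Psi^q\le P(\Psi)\le Cr^{-2}\Psi,\qquad|P(V)-V^q|=o(1)P(\Psi).$$
*Moreover $\Psi\le CV$, except on the part $r\ge\mu^{1/2}$ of the exterior, where $P(V)\ge V^q$. The constants $c,C$ do not depend on $K$.*

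*Proof.* *Necks.* Take $\Psi=\psi+\psi_2$, where
$$\psi=K^{-\alpha}(U_{0,\mu_j/K}+U_{0,K\mu_{j+1}}),\qquad\psi_2=\mu_j^{-\alpha}(\ell_j/r)^\beta.$$
Then $\psi\asymp V\asymp\mu_j^{-\alpha}(1+(\ell_j/r)^{2\alpha})\ge1$ and $\psi_2\le CV$. By (2.1), $\rho(\Psi)\ge c(K^2V^q+r^{-2}\psi_2)$ for large $K$.

To estimate the error, take a sequence of points.

If $r\asymp\ell_j$, then $\mu_j^\alpha V(\ell_j\,\cdot)$ converges smoothly to a function $a+b\,r^{-2\alpha}$. So both $P(V)$ and $V^q$ are $o(r^{-2}\psi_2)$.

If $r/\ell_j\to\infty$ let $V'=V_j$, and if $r/\ell_j\to0$ let $V'=V_{j+1}$. Then $V-V'=o(\psi_2)$, with two scale-invariant derivatives. (For $j=0$, use $\mu^\alpha G\le C\mu^{\theta/2}\psi_2$.) Either $V'=v_0$, or $V'$ is a bubble and tends to $\infty$. In both cases
$$\mathcal A[V]=A'+o(V^q+r^{-2}\psi_2),\qquad f(A')=(V')^q,\qquad|A'|\le CV^q.$$
Homogeneity and continuity of $f$ give $|P(V)-V^q|=o(V^q+r^{-2}\psi_2)$.

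*Exterior.* Take $\Psi=\psi+\psi_2$, where $\psi=\chi K^{-\alpha}U_{0,K\mu}$ and $\psi_2=\mu^{\beta/2}G\asymp(\mu/r^2)^{\beta/2}$. Here $V\asymp\mu^\alpha r^{-2\alpha}$ and $r^\alpha\psi_2\le C\mu^{\theta/2}$. As in (3.2),
$$\rho(\Psi)\ge c(K^2\psi^q+r^{-2}\psi_2)\ge cK^2\Psi^q.$$
By (2.1), $\mathcal A[V]=\frac12V^qI+O(r^{-2}\mu^\alpha G)$. Monotonicity of $f$ gives
$$|P(V)-V^q|\le Cr^{-2}\mu^\alpha G\le C\mu^{\theta/2}P(\Psi).\tag{3.3}$$
For $r\le\mu^{1/2}$ we have $\psi_2\le CV$. For $r\ge\mu^{1/2}$, (3.2) gives $P(V)\ge c\mu^{\theta/2}r^{-2}V$, while $V^q\le C\mu r^{-2}V$. ∎

### The projected equation

On the cores put $\Psi=V$ and $\Theta=V^q$. Elsewhere put $\Theta=P(\Psi)$. For a function $\varphi$ and vectors $\mathbf c_j\in\mathbb R^{n+1}$, one for each $p$ and $1\le j\le N$, let
$$\|(\varphi,\mathbf c)\|=\sup|\varphi|/\Psi+\max|\mathbf c_j|.$$
For $t\in[0,1]$ consider
$$P(v)=v^q+(1-t)\big(P(V)-V^q\big)+V^q\sum\mathbf c_j\cdot Z_j,\qquad\int Z_j\frac{v-V}{V}\,dV_S=0\ \text{ for all }p,j.\tag{$E_t$}$$
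A *$\delta$-solution* is an admissible solution of some $(E_t)$ with $\|(v-V,\mathbf c)\|\le\delta$. For example, $(V,0)$ solves $(E_0)$. For small $\delta$ the right side of $(E_t)$ is at least $cv^q$, by (3.2) and Lemma 3.1.

By (L), along any sequence of $\delta$-solutions with $\delta,\mu\to0$,
$$v/V_j\to1\quad\text{in }C^\infty_{\rm loc}\text{ of the }j\text{-th punctured sphere}.\tag{3.4}$$
In Case II, also $v\to v_0$ in $C^\infty_{\rm loc}(M\setminus\Lambda)$.

**Proposition 3.2.** *Fix $K$ large and then $\delta$ small. For small $\mu$, $(E_1)$ has a unique $\delta$-solution. It depends continuously on the parameters $(t_j,\zeta_j)$, and $\|(v-V,\mathbf c)\|=o(1)$.*

*Proof.* Given two $\delta$-solutions $v,v'$, put $v_s=sv+(1-s)v'$ and
$$L=\int_0^1\big(P'(v_s)-qv_s^{q-1}\big)\,ds.$$
This operator is elliptic by Lemma 2.1. On the necks and the exterior,
$$L\Psi\ge P(\Psi)-C\Psi^q\ge\tfrac12P(\Psi)\tag{3.5}$$
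once $K$ is large. We claim that, for small $\delta$ and $\mu$,
$$L\varphi=V^q\sum\mathbf c_j\cdot Z_j+e,\quad\int Z_j\frac\varphi V\,dV_S=0\quad\Longrightarrow\quad\|(\varphi,\mathbf c)\|\le C\sup\frac{|e|}\Theta.\tag{3.6}$$

Otherwise there is a sequence with $\delta,\mu\to0$, $\|(\varphi,\mathbf c)\|=1$ and $\sup|e|/\Theta\to0$. By (3.5) and the maximum principle,
$$\sup_M|\varphi|/\Psi\le C\sup_{\rm cores}|\varphi|/V+o(1).$$
So on some core, $\sup|\varphi|/V+|\mathbf c_j|\ge c$.

Suppose first that this is not the main core. By (3.4) and interior estimates, $(\varphi/V_j,\mathbf c_j)$ converges to a nonzero pair $(\Phi,\hat{\mathbf c})$. The function $\Phi$ is bounded and solves
$$-\tfrac2{n\alpha}(\Delta+n)\Phi=\hat{\mathbf c}\cdot Z,\qquad\int Z\Phi=0$$
on the punctured sphere, where $Z=\lim Z_j$. The punctures are removable. Pairing with $X$ gives $\hat{\mathbf c}=0$, and then the constraint gives $\Phi=0$, a contradiction. On the main core the same argument contradicts the nondegeneracy of $g_0$. This proves (3.6).

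We apply (3.6) three times.

- With $v'=V$, it shows that every $\delta$-solution has $\|(v-V,\mathbf c)\|=o(1)$.
- With two solutions of the same $(E_t)$, it gives uniqueness.
- With $v'=v$, it shows that the linearization of $(E_t)$ in $(v,\mathbf c)$, which has index zero, is invertible.

Hence the set of $t$ for which a $\delta$-solution exists is open and contains $0$. It is also closed. For a fixed configuration, $v$ is bounded above. It is bounded below because $v^{(n-2)/(2\alpha)}$ is a positive supersolution of the conformal Laplacian and $v\ge V/2$ on the cores. So (L) gives compactness. Continuity in the parameters follows from the implicit function theorem and uniqueness. ∎

From now on $v$ is this solution and $\tilde g=g_v=e^{2w}g$. Thus $S(\tilde g)=1$ outside the supports of the functions $\mathbf c_j\cdot Z_j$. Since $v\le Cr^{-\alpha}$, rescaling (L) gives
$$re^w+r|\partial w|+r^2|\partial^2w|\le C.\tag{3.7}$$

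**Lemma 3.3.** *In Case I let $m_p=o(1)$ be the maximum of $|v/V-1|$ on the sphere $r=K\mu$ around $p$. Then $v\le CV$ on the exterior, and near $p$*
$$|v/V_1-1|\le C(m_p+r^\theta)\qquad(K\mu\le r\le r_0).\tag{3.8}$$

*Proof.* Let $\Psi'=m_p\psi+\mu^\alpha G$, with $\psi$ as in the exterior part of Lemma 3.1. Since $m_p\to0$,
$$P(\Psi')\ge c(K^2m_p\psi^q+r^{-2}\mu^\alpha G).$$
Take $L$ with $v'=V$. Its coefficient $qv_s^{q-1}\le C\Psi^{q-1}$ is bounded both by $C(1+\psi^{q-1})$ and by $CK^{-2}r^{-2}$. Also $\psi\le Cr^{-2}\mu^\alpha G$. Hence $L\Psi'\ge\frac12P(\Psi')$ for large $K$. By (3.3), $|L(v-V)|\le CP(\Psi')$. The maximum principle gives $|v-V|\le C\Psi'$. ∎

## 4. The leading term of the metric

Write $B=g^{-1}A_g-\frac12I$. Then
$$S=1+a_1\sigma_1(B)+a_2\sigma_2(B)+O(|B|^3),\qquad a_1=\frac{2k}n,\quad a_2=\frac{4k(k-1)}{n(n-1)}.$$
In this section $h$ denotes a trace-free symmetric endomorphism field on $\mathbb S^n$. We call $\gamma=h+2uI$ a *correction* of $h$ if its linearized scalar curvature vanishes, that is,
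$$2(n-1)(\Delta+n)u=\operatorname{div}\operatorname{div}h.\tag{4.1}$$
Corrections exist because $\nabla^2X_a$ is pure trace. They are unique up to $\ker(\Delta+n)$.

For a correction, $S(g_Se^{t\gamma})=1+t^2Q(\gamma)+O(t^3)$, where
$$Q(\gamma)=-\tfrac{a_2}2|\dot B|^2+O\big(|\gamma||\nabla^2\gamma|+|\nabla\gamma|^2+|\gamma|^2\big)\tag{4.2}$$
and $\dot B$ is the linearization of $B$ in the direction $\gamma$.

Put $h_\zeta(y)=h^{(D)}(y+\zeta)$. If $s$ is the spherical distance to $\infty$, then $|\nabla^lh_\zeta|\le Cs^{-D-l}$. So $h_\zeta$ belongs to the Sobolev space $W^{2,2}(\mathbb S^n)$ when $2D+4<n$.

**Lemma 4.1.** *Let $D\le n-2$.*

*(a) The linearization $\dot C$ at $t=0$ of the Cotton tensor of $r^{-4}\exp(th^{(D)})$ is not identically zero.*

*(b) If $\gamma=h_\zeta+2uI$ with $u\in C^\infty(\mathbb R^n)$, and $\dot B\in L^2(\mathbb S^n)$, then $2D+4<n$.*

*Proof.* (a) Use the flat coordinates $z=x/r^2$. The linearized Weyl tensor $\dot W\ne0$ is homogeneous of degree $-D-2$ in $z$. If $\dot C=0$, then $\dot W$ satisfies the second Bianchi identity and is divergence free, so its components are harmonic. By (K), $|\dot W|^{(n-3)/(n-1)}$ is subharmonic on $\mathbb R^n\setminus\{0\}$. Averaging over spheres gives
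$$(D+2)\frac{n-3}{n-1}\ge n-2.$$
This is false for $D+2\le n$.

(b) The linearized Cotton tensor at $g_S$ equals $d^\nabla\dot B$ and does not depend on $u$. Substitute $y=\lambda x$ and let $\lambda\to\infty$. Then $\lambda^2g_S\to4r^{-4}dx^2$ and $\lambda^{-D}h_\zeta\to h^{(D)}$, so $d^\nabla(\lambda^{-D}\dot B)\to\dot C$. On a fixed annulus in $x$, the squared $L^2$ norm of the covariant tensor $\lambda^{-D}\dot B$ is $o(\lambda^{n-4-2D})$. If $2D+4\ge n$, this forces $\dot C=0$, contradicting (a). ∎

**Lemma 4.2.** *Let $2D+4<n$. There is a polynomial $\mathcal W>0$ on $\mathbb R^n$, of degree at most $2D$, such that for every correction $\gamma\in W^{2,2}$ of $h_\zeta$,*
$$\int_{\mathbb S^n}Q(\gamma)X\,dV_S=\big(2D\,\mathcal W(\zeta),\nabla\mathcal W(\zeta)\big).$$
*Here $X$ is defined with $\zeta_j=\zeta$.*

*Proof.* Although $S$ need not be variational, its second order Taylor polynomial is. Let
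$$\mathcal F(g)=\frac{a_2}{n-4}\int\sigma_2(B)\,dV+\Big(a_1+\frac{n-1}{n-4}a_2\Big)\int\frac{R_g-(n-1)(n-2)}{2(n-1)(n-2)}\,dV.$$
For $l\le2$, the derivative of $\int\sigma_l(A)\,dV$ in the direction $2\varphi g$ is $(n-2l)\int\sigma_l(A)\varphi\,dV$ [V]. It follows that
$$d\mathcal F_g(2\varphi g)=\int\big(a_1\sigma_1(B)+a_2\sigma_2(B)\big)\varphi\,dV.\tag{4.3}$$
By symmetry, the full gradient of $\mathcal F$ at $g_S$ is a multiple of $g_S$, and by (4.3) it vanishes. The Hessian $\mathcal F''$ at $g_S$ is continuous on $W^{2,2}$ and annihilates Lie derivatives of $g_S$. By (4.3), $\mathcal F''(\gamma,\varphi I)=0$ for every correction $\gamma$. So
$$\mathcal Q(h,h')=-\tfrac12\mathcal F''(\gamma,\gamma')$$
does not depend on the choice of corrections.

*Positivity.* Decompose $\gamma=h^{TT}+\mathcal L_\xi g_S+\varphi g_S$, with $h^{TT}$ trace free and divergence free. The linearized scalar curvature vanishes, so $\varphi\in\ker(\Delta+n)$, and $\varphi g_S$ is also a Lie derivative. On $h^{TT}$, the Hessian of $\int\sigma_2(B)$ is $-\int|\dot B|^2$. The Hessian of $\int(R-(n-1)(n-2))$ is $-\frac12\int(|\nabla h^{TT}|^2+2|h^{TT}|^2)$ [Be, 4.60]. Hence $\mathcal Q(h,h)>0$ unless $h^{TT}=0$, in which case the linearized Weyl tensor vanishes. By (C), the polynomial $\mathcal W(\zeta)=\mathcal Q(h_\zeta,h_\zeta)$ is positive.

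*The identity.* Let $h$ be smooth, let $g_t=g_Se^{t\gamma}$, and let $Y$ be a conformal field of $g_S$. Then
$$\mathcal L_Yg_t=\big(\tfrac2n\operatorname{div}Y+2tYu\big)g_t+t\,g_S\mathcal L_Yh+O(t^2).$$
Diffeomorphism invariance gives $d\mathcal F_{g_t}(\mathcal L_Yg_t)=0$. By (4.3), the coefficient of $t^2$ in this identity yields
$$\frac1n\int Q(\gamma)\operatorname{div}Y=2\mathcal Q(h,\mathcal L_Yh).$$
Cutoffs of $h_\zeta$ converge to it in $W^{2,2}$. So do their Lie derivatives along $Y_a$, because $Y_a$ vanishes at $\infty$. The identity therefore holds for $h_\zeta$. Finally, $\mathcal L_{Y_0}h_\zeta=D\,h_\zeta$, and $\mathcal L_{Y_a}h_\zeta=\partial_{\zeta_a}h_\zeta$ for $a\ge1$. ∎

**Choice of $R_0$.** When $2D+4<n$, the function
$$\Upsilon(\zeta)=\log(1+|\zeta|^2)-\frac1{2D}\log\mathcal W(\zeta)$$
tends to $+\infty$ at infinity. Consider the semialgebraic set
$$\{\zeta:\nabla\Upsilon(\zeta)=-\lambda\zeta\text{ for some }\lambda\ge0\}.\tag{4.4}$$
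If it were unbounded, the curve selection lemma would give a $C^1$ curve in it along which $|\zeta|$ increases to $\infty$. Along that curve $\Upsilon$ would be nonincreasing, which is impossible. We fix $R_0\ge1$ so that (4.4) lies in $\{|\zeta|<R_0\}$ for every $p$ with $2D+4<n$.

## 5. Excess of scalar curvature in the exterior

Where $S(\tilde g)=1$, Maclaurin's inequality gives $R_{\tilde g}\ge n(n-1)$. The next lemma makes this quantitative.

**Lemma 5.1.** *In Case I there is $r_1\in(0,r_0/2)$ such that, near each $p$ and for small $\mu$, we have $\frac12\le v/V_1\le2$ on $\{K\mu\le r\le2r_1\}$ and*
$$\int_{\{\mu^{1/n}<r<r_1\}}\big(R_{\tilde g}-n(n-1)\big)\,dV_{\tilde g}\ge c\,\mu^{\,n-2-\frac1{2n}}.$$

*Proof.* *Step 1: monotonicity.* The bound on $v/V_1$ follows from (3.8). Interpolating between (3.7) and (3.8), we may choose $r_1$ so that $|Ew+2|\le\frac14$ and
$$\tfrac12\mathcal L_E\tilde g=(1+Ew+O(r^2))\,\tilde g\le-\tfrac12\tilde g\qquad(\mu^{1/n}\le r\le r_1).$$
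The tensor $T_1=\sigma_1\tilde g-A_{\tilde g}$ is divergence free and has trace $R_{\tilde g}/2$. It is positive because $\Gamma_k\subset\Gamma_2$. Let $\mathbf n$ be the unit normal in the direction of $E$, and put
$$J(r)=\int_{|x|=r}T_1(E,\mathbf n)\,dA_{\tilde g},\qquad\mathcal M(r)=\int_{r<|x|<r_1}\operatorname{tr}T_1\,dV_{\tilde g}.$$
Since $E$ is normal to the spheres, $0\le J(r)\le-r\mathcal M'(r)$. The divergence theorem gives $J(r_1)-J(r)\le-\frac12\mathcal M(r)$. Therefore $r^{1/2}\mathcal M(r)$ is nonincreasing.

*Step 2: a limit metric.* Take a sequence with $\mu\to0$. By (3.7) and Lemma 3.3, $(2\mu)^{-2}\tilde g$ converges on $M\setminus\Lambda$, in $C^1_{\rm loc}$ and weakly-$*$ in $W^{2,\infty}_{\rm loc}$, to
$$g_\infty=u^{4/(n-2)}g,\qquad u>0,\qquad u=r^{2-n}(1+O(r^\theta))\ \text{ at each point of }\Lambda.$$
The Schouten tensors converge weakly. By convexity, $g^{-1}A_{g_\infty}\in\overline\Gamma_2$ almost everywhere.

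*Step 3: $R_{g_\infty}$ does not vanish identically near $p$.* Suppose it does. Then $u$ solves a linear equation in a punctured neighbourhood of $p$. So it is smooth there, and its expansion may be differentiated. Since $|A|^2\le\sigma_1(A)^2$ on $\overline\Gamma_2$, we get $A_{g_\infty}=0$ near $p$.

If $D\le n-2$, the conformal transformation law shows that the Cotton tensor of $g_\infty$ is $\dot C+O(r^{D-3+\theta})$. Here $\dot C$ is homogeneous of degree $D-3$. So $\dot C=0$, contradicting Lemma 4.1(a).

Let $D=n-1$. The conformal Laplacian $L_g$ is positive by (b). Since $L_gr^{2-n}=O(r^{-1})$, its normalized Green function satisfies
$$\mathcal G_p=r^{2-n}+a_p+O(r^{1/2}),$$
with the corresponding derivative bounds. The mass of $\mathcal G_p^{4/(n-2)}g$ is a positive multiple of $a_p$. By (M), $a_p\ge0$, with equality only for the conformal sphere; see [LP].

Since $L_gu\ge0$, the maximum principle gives $u\ge\sum_{p'\in\Lambda}\mathcal G_{p'}$. The singularity of $u-\mathcal G_p=o(r^{2-n})$ at $p$ is removable. Hence
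$$u=r^{2-n}+a+O(r^{1/2}),\qquad a\ge a_p+\sum_{p'\ne p}\mathcal G_{p'}(p)>0,$$
where the last inequality uses (b). Put
$$\varphi=u^{-2/(n-2)}=r^2-\tfrac{2a}{n-2}r^n+O(r^{n+1/2}).$$
The condition $A_{g_\infty}=0$ implies that $\nabla^2\varphi+\varphi A_g$ is pure trace. But $h=O(r^{n-1})$, so the trace-free part of this tensor equals that of $-\frac{2a}{n-2}\partial^2r^n$ up to $o(r^{n-2})$. That part is nonzero of order $r^{n-2}$, a contradiction.

*Step 4: conclusion.* By Step 3, along the subsequence, $\mathcal M(r_2)\ge c\mu^{n-2}$ for some fixed $r_2<r_1$. Step 1 gives $\mathcal M(\mu^{1/n})\ge c\mu^{n-2-1/(2n)}$. The $\tilde g$-volume of $\{\mu^{1/n}<r<r_1\}$ is $O(\mu^{n-1})$, which is of lower order. Since the sequence was arbitrary, the lemma follows. ∎

## 6. The balancing formula

Put $d=\min(D,n-3)\ge2$ and $c_*=4^k|\mathbb S^{n-1}|/n$. Define
$$F_j=(F_j^0,F_j')=k\int(\mathbf c_j\cdot Z_j)X\,dV_S\in\mathbb R\times\mathbb R^n.$$
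Then $F_j=0$ if and only if $\mathbf c_j=0$.

We call the puncture $\infty$ of the first sphere in Case I the *exterior puncture*. All other punctures are *neck punctures*.

**Proposition 6.1.** *Take $p\in\Lambda$, a sequence of configurations with $\mu\to0$, and indices $1\le j<N$. Along a subsequence $\zeta_j\to\zeta$, and there are numbers $\mathcal N>0$ and $m_{\rm out}\ge0$ such that the finite limits*
$$m_W=\lim\mu_j^{2d}/\mathcal N,\qquad m_{\rm in}=c_*\lim H_j/\mathcal N$$
*exist and*
$$\frac{F_j}{\mathcal N}\to m_W\big(2D\,\mathcal W(\zeta),\nabla\mathcal W(\zeta)\big)+m_{\rm out}(1,0)-m_{\rm in}\Big(1,\frac{2\zeta}{1+|\zeta|^2}\Big).\tag{6.1}$$
*Moreover:*

1. *$m_W=0$, and the first term is absent, unless $2D+4<n$.*
2. *$m_W$, $m_{\rm out}$ and $m_{\rm in}$ are not all zero.*
3. *If $\infty$ is a neck puncture, then $m_{\rm out}=c_*\lim H_{j-1}/\mathcal N$.*
4. *If $j=1$ and $H_1/\mu^\theta\to\infty$, then $m_W=m_{\rm out}=0$.*

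*Proof.* **Step 1: correction and normalization.** Let $\eta=\mu_j^d$, and let $s_\infty$ be the spherical distance to $\infty$. Regard $\chi h$, with $h$ from (C), as an endomorphism field on the $j$-th sphere. It is supported in $\{s_\infty\ge c\mu_j\}$, and its $l$-th derivatives are $O(\eta s_\infty^{-d-l})$.

Let $\gamma=\chi h+2uI$ be its correction with $\int Z_ju=0$. Since $0<d<n-2$, the Green representation for (4.1) and Schauder estimates give
$$|\nabla^l\gamma|\le C_l\,\eta\,(s_\infty+\mu_j)^{-d-l}.\tag{6.2}$$
Put $\bar g=g_Se^\gamma$ and $\tau=\eta s_\infty^{-d-2}$. The tensor $B$ of $\bar g$ satisfies
$$|B|\le C\tau,\qquad|\sigma_1(B)|\le Cs_\infty^2\tau^2.\tag{6.3}$$
Write $\tilde g=e^{2\phi}\bar g$, so that $e^{\alpha(\phi+u)}=v/V_j$.

Near a puncture, let $s$ be the spherical distance to it. Fix $s_1$ so small that the balls $\{s\le2s_1\}$ are disjoint and miss $\operatorname{supp}Z_j$. At a neck puncture, write $(\epsilon,H)$ for $(\epsilon_j,H_j)$ if the puncture is $-\zeta_j$, and for $(\epsilon_{j-1},H_{j-1})$ if it is $\infty$. In the second case $\mu_j\le C\epsilon^2$. Proposition 3.2, (6.2) and the definition of $\epsilon$ give, for $\epsilon\le s\le s_1$,
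$$e^{\alpha\phi}=1+(\epsilon/s)^{2\alpha}+o(1),\qquad\tau\le C\big(\mu+(\epsilon/s)^4\big),\qquad s^{n-1}\tau^2\le C(\eta^2+\epsilon^{n-1}).\tag{6.4}$$
For the last bound at $\infty$, note that $s^{n-1}\tau^2$ is a multiple of a power of $s$, so it suffices to check the endpoints.

Let $\Omega$ be the sphere with $\{s<\epsilon\}$ removed at each neck puncture and $\{r>2r_1\}$ removed at an exterior puncture. With $\kappa=1/(4n)$, define
$$\mathcal N=\|\phi\|_{L^1(\Omega)}+|\mathbf c_j|+\eta^2+\sum_{\text{neck punctures}}\Big(H+\sup_{\epsilon\le s\le s_1}s^{n-1}|\phi|\Big)+\big[\mu^{n-2-\kappa}\big].$$
The bracketed term is included only when there is an exterior puncture. The function $\phi$ is bounded on $\Omega$ and tends to $0$ locally, so $\mathcal N\to0$.

Away from the punctures, (3.4) shows that $S(e^{2\phi}\bar g)-S(\bar g)$ is a linear elliptic operator applied to $\phi$. Its coefficients converge smoothly to those of $-\frac{2k}n(\Delta+n)$. Passing to a subsequence, $\phi/\mathcal N\to\Phi$ and $\gamma/\eta\to\hat\gamma$ locally smoothly, $\mathbf c_j/\mathcal N\to\hat{\mathbf c}$, and
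$$-\tfrac{2k}n(\Delta+n)\Phi=k\,\hat{\mathbf c}\cdot Z-m_WQ(\hat\gamma)\tag{6.5}$$
away from the punctures. If $d=D$, the trace-free part of $\hat\gamma$ is $h_\zeta$.

**Step 2: neck punctures.** We prove that
$$|\phi|\le C\mathcal Ns^{2-n}\quad(\epsilon\le s\le s_1),\qquad\lim_{s\to0}s^{n-2}\Phi=\frac{4^k}{2k(n-2)}\lim\frac H{\mathcal N}.\tag{6.6}$$

Fix $\delta_1\in(0,\frac14)$. We work on $K_1\epsilon\le s\le1/K_1$, with $K_1$ large. Put
$$e=s^\theta+(\epsilon/s)^\theta+\mu,\qquad\omega=\min(K_1^{-\theta},\mathcal Ns^{1-n}).$$
By (6.4), $\tau\le Ce$ and $\tau^2+|\phi|\le C\omega$. For a constant $C_1$ chosen below, define radial functions
$$M_\pm=4^k(1\pm\delta_1)H\pm C_1\int_{K_1\epsilon}^s\Big(\frac{He(t)}t+\omega(t)t^{n-1}\Big)dt,\qquad z_\pm=(1+s^{-n}M_\pm)^{1/k},$$
$$\psi_\pm=\pm\max_{s=1/K_1}|\phi|+\frac12\int_s^{1/K_1}t\,(z_\pm(t)-1)\,dt.$$
Since $\epsilon\ge c\mu^{2n}$, we have $\mu\log\epsilon\to0$. So, given $C_1$ and $\delta_1$, for large $K_1$ and small $\mu$,
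$$C_1\Big(\sup e+\sup\omega+\int e\,\frac{dt}t\Big)\le\delta_1.$$
As $\omega s^{n-1}$ is nondecreasing, it follows that
$$|M_\pm-4^kH|\le2\cdot4^k\delta_1H+C_1s^n\omega,\qquad z_\pm^k\ge\tfrac12(1+Hs^{-n}).\tag{6.7}$$

*The differential inequality.* The constants in this paragraph do not depend on $C_1$, $\delta_1$ or $K_1$. Put
$$\lambda=Hs^{-n}+C_1\omega,\qquad b=\lambda(1+\lambda)^{1/k-1}.$$
Then $b(1+b)^{k-1}\le C\lambda$ and $s^2b\le Ce$.

In $g_S$-normal coordinates, the matrix $J_\pm=\frac12I-\partial^2\psi_\pm$ has eigenvalues $z_\pm/2$, with multiplicity $n-1$, and $(sz_\pm)'/2$. Hence $|J_\pm-\frac12I|\le Cb$ and
$$S(J_\pm)=\frac{(s^nz_\pm^k)'}{ns^{n-1}}=1\pm\frac{C_1}n\,(eHs^{-n}+\omega).$$
Write $A[\psi]=\bar g^{-1}A_{e^{2\psi}\bar g}$. By (6.2), in a $\bar g$-orthonormal frame close to the coordinate frame,
$$A[\psi_\pm]=J_\pm+B+\mathcal R,\qquad|\mathcal R|\le C(s^2+\mu+s^2b)\,b\le Ceb.$$
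Since $S$ is a polynomial of degree $k$, for $t\in[0,1]$ we have
$$|S(J_\pm+tB+t\mathcal R)-S(J_\pm)|\le|S(\tfrac12I+tB)-1|+C|B|\,b(1+b)^{k-2}+C|\mathcal R|(1+b)^{k-1}.$$
By (6.3) the right side is at most $C(\tau^2+e\lambda)$. Also $S(A[\phi])=e^{2k\phi}=1+O(\omega)$. Using $C_1e\le1$, we obtain
$$|S(J_\pm+tB+t\mathcal R)-S(J_\pm)|+|S(A[\phi])-1|\le C_0(eHs^{-n}+\omega).$$
Choose $C_1=2nC_0$. Then
$$S(A[\psi_-])<S(A[\phi])<S(A[\psi_+]).\tag{6.8}$$
Moreover $A[\psi_+]\in\Gamma_k$. Indeed, $J_+\in\Gamma_k$ because it has $n-1$ positive eigenvalues and $S(J_+)>0$, and $S$ stays positive on the segment from $J_+$ to $A[\psi_+]$.

*Comparison.* Clearly $\psi_-\le\phi\le\psi_+$ at $s=1/K_1$. For $a>0$,
$$\frac12\int_{K_1\epsilon}^{1/K_1}t\big((1+4^kaHt^{-n})^{1/k}-1\big)\,dt\to\frac{a^{1/k}}\alpha K_1^{-2\alpha}.$$
By (6.4), $\phi\to\alpha^{-1}\log(1+K_1^{-2\alpha})$ on $s=K_1\epsilon$. Taking $a=1\pm\delta_1$ and $K_1$ large, we get $\psi_-\le\phi\le\psi_+$ there too.

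At an interior maximum of $\phi-\psi_+$ we would have $A[\phi]\ge A[\psi_+]\in\Gamma_k$. At an interior minimum of $\phi-\psi_-$ we would have $A[\psi_-]\ge A[\phi]\in\Gamma_k$. Both contradict (6.8). Hence $\psi_-\le\phi\le\psi_+$ throughout.

Since $|z_\pm-1|\le C\mathcal Ns^{-n}$, this gives the first part of (6.6) for $s\ge K_1\epsilon$. For $\epsilon\le s\le K_1\epsilon$ it holds because $\phi$ is bounded and $H\epsilon^{2-n}\ge1$. For the second part, divide by $\mathcal N$ and pass to the limit at fixed $s$, using (6.7) and $s^n\omega\le\mathcal Ns$. Then let $s\to0$, and finally $\delta_1\to0$.

By (6.4), $m_WQ(\hat\gamma)=O(s^{1-n})$ is integrable near the puncture. So (6.6) shows that (6.5) holds across the puncture once we add a point mass of weight $c_*\lim H/\mathcal N$ to its right side.

Suppose $\infty$ is a neck puncture and $m_W>0$. Then $\mu_j^{2d}\ge cH_{j-1}\ge c\mu_j^{(n-2k)/2}$. Hence $2d+4\le4d\le n-2k<n$, and in particular $d=D$.

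**Step 3: the exterior puncture.** Here $j=1$ and $s\ge c\mu$ on $\Omega$. Checking the endpoints again, (6.3) gives
$$|R_{\bar g}-n(n-1)|\le C\eta^2s^{-2d-2}\le C\mathcal Ns^{\kappa-n}.$$
Let $\chi_2$ be a cutoff equal to $1$ for $r\le r_1$ and to $0$ for $r\ge2r_1$. Put $U=\chi_2(e^{(n-2)\phi/2}-1)$. On the whole ball $\{s\le s_1\}$, the scalar curvature equation gives
$$-\Delta_{\bar g}U=\nu+O(|\phi|\mathbf 1_\Omega+\mathcal Ns^{\kappa-n})+\mathcal E,\tag{6.9}$$
where
$$\nu=\tfrac{n-2}{4(n-1)}\,\chi_2\big(R_{\tilde g}-n(n-1)\big)e^{(n+2)\phi/2}\ge0.$$
The term $\mathcal E$ comes from the cutoff. By (3.7) it is $O(\mu^{-2})$ and is supported where $s\asymp\mu$. Thus $\|\mathcal E\|_{L^1}\le C\mu^{n-2}=o(\mathcal N)$.

Test (6.9) against a fixed cutoff equal to $1$ near the puncture. This gives $\int\nu\le C\mathcal N$. By Lemma 5.1,
$$\mathcal N\ge c\,\mu^{n-2-2\kappa},\qquad\text{so}\qquad\mu^{n-2-\kappa}=o(\mathcal N).\tag{6.10}$$

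By (6.2), $\bar g$ is uniformly equivalent to $g_S$ and converges to it away from $\infty$. The right side of (6.9) has $L^1$ norm $O(\mathcal N)$. Stampacchia's estimate for uniformly elliptic divergence form equations with $L^1$ data [St] therefore bounds $U/\mathcal N$ in $W^{1,a}$ for every $a<n/(n-1)$. Hence $\mathbf 1_\Omega\phi/\mathcal N\to\Phi$ in $L^1$ near the puncture, and we may pass to the limit in (6.9).

It follows that $-\Delta\Phi$ is the sum of a finite nonnegative measure and an integrable function. So $m_WQ(\hat\gamma)$ is integrable, and (6.5) holds across $\infty$ once we add a point mass of some weight $m_{\rm out}\ge0$.

Suppose $m_W>0$. By (6.10), $2d+2<n$, so $d=D$ and the error term in (4.2) is integrable. Since $a_2>0$, we get $\dot B\in L^2$. Lemma 4.1(b) gives $2D+4<n$. Statements 1 and 3 are now proved.

**Step 4: conclusion.** On $\mathbb S^n$ we have
$$-\tfrac{2k}n(\Delta+n)\Phi=k\,\hat{\mathbf c}\cdot Z-m_WQ(\hat\gamma)+m_{\rm out}\delta_\infty+m_{\rm in}\delta_{-\zeta}.$$
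If $m_W>0$, then $\hat\gamma\in W^{2,2}$ by (6.2), and it is a correction of $h_\zeta$. Pairing with $X$ and using Lemma 4.2 and (3.1) gives (6.1).

Suppose $m_W=m_{\rm out}=m_{\rm in}=0$. Then $\hat{\mathbf c}=0$ and $\Phi\in\ker(\Delta+n)$. The constraint $\int Z_j(e^{\alpha(\phi+u)}-1)=0$ and the normalization of $u$ give
$$\int Z_j\phi=O(\eta^2+\mathcal N^2)=o(\mathcal N).$$
So $\Phi=0$. By (6.6), (6.10) and the $L^1$ convergence in Step 3, every term in the definition of $\mathcal N$ is then $o(\mathcal N)$. This contradiction proves statement 2.

For statement 4, we have $\mathcal N/\mu^\theta\to\infty$, so $m_W=0$. In Case II, $H_0\le C\mu^{1/2}$, so $m_{\rm out}=0$. In Case I, $m_p\le C(\mathcal N+\eta+\mu^\theta)\le C\mathcal N$. Then (3.8) shows that $\Phi$ is bounded near $\infty$, so again $m_{\rm out}=0$. ∎

## 7. Choice of the parameters

The errors in (6.1) could accumulate along a long chain of spheres. A Pohozaev identity prevents this.

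**Lemma 7.1.** *If $1\le i<j<N$ and $\mathbf c_{i+1}=\dots=\mathbf c_j=0$, then*
$$|H_j-H_i|\le o(1)(H_i+H_j)+C\ell_i^2.$$

*Proof.* Let $g^\flat=e^{2w}dx^2$, and let $T_k=\sum_{l=0}^k(-1)^l\sigma_{k-l}A^l$ be the Newton tensor of its Schouten tensor. It has trace $(n-k)\sigma_k$. It is divergence free because $g^\flat$ is conformally flat [V]. Put $\sigma^*=\sigma_k(\frac12I)$. Since $E$ is a conformal field of $g^\flat$,
$$\operatorname{div}\Big(T_kE-\frac{n-k}n\sigma^*E\Big)=\frac{n-k}n\big(\sigma_k(g^\flat)-\sigma^*\big)\operatorname{div}E.$$
Let $\Pi(r)$ be the flux of the field on the left through $\{|x|=r\}$.

On $\ell_j\le r\le2\ell_i$ we have $\sigma_k(\tilde g)=\sigma^*$. By (3.7) and $h=O(r^2)$, the right side times $dV_{g^\flat}$ is bounded there by $Cr^{2-n}dx$. So $\Pi$ varies by at most $C\ell_i^2$ on this interval.

On the scale $r\asymp\ell_i$, the metrics $\epsilon_i^{-2}g^\flat$ converge in $C^1$ and weakly-$*$ in $W^{2,\infty}$. The limit is $e^{2u}(dt^2+g_{\mathbb S^{n-1}})$ with $e^{\alpha u}=2\cosh\alpha(t-t_0)$. The entries of $T_k$ are linear combinations of $k\times k$ minors of $A$, and minors of Hessians are weakly continuous. Hence the mean of $\Pi/H_i$ over $[\ell_i,2\ell_i]$ converges to
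$$|\mathbb S^{n-1}|\binom{n-1}k2^{-k}e^{(n-2k)u}(1-\dot u^2)^k=2^k\binom{n-1}k|\mathbb S^{n-1}|>0.$$
The $\sigma^*$ term contributes only $O(\epsilon_i^n)=o(H_i)$. The same limit holds with $j$ in place of $i$, and the lemma follows. ∎

**Proposition 7.2.** *For all small $\mu$ and all $N$, there is a configuration such that, at each $p$,*
$$\mathbf c_j=0,\qquad\tfrac12H_1\le H_j\le2H_1\quad(1\le j<N),\qquad c\mu^{2d}\le H_1\le C\mu^\theta.$$

*Proof.* The parameters range over a compact convex set. Map each $(t_j,\zeta_j)$ to $(t_j,\zeta_j)+F_j$, and project back to this set. By Brouwer's theorem this map has a fixed point. At a fixed point:

- $F_j^0\le0$ unless $t_j=\mu^{\theta/n}$;
- $F_j^0\ge0$ unless $t_j=\mu^{4n}$;
- $F_j'=\lambda\zeta_j$ for some $\lambda\ge0$, and $F_j'=0$ unless $|\zeta_j|=R_0$.

Take any sequence of such fixed points with $\mu\to0$, and apply Proposition 6.1.

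*If $F_j^0=0$, then eventually $F_j=0$.* Indeed, (6.1) gives $m_{\rm in}=2Dm_W\mathcal W+m_{\rm out}$, and hence
$$\frac{F_j'}{\mathcal N}\to-2D\,m_W\mathcal W\,\nabla\Upsilon(\zeta)-m_{\rm out}\frac{2\zeta}{1+|\zeta|^2}.$$
By statement 2, $m_W$ and $m_{\rm out}$ are not both zero. If $|\zeta|=R_0$, this limit is not a nonnegative multiple of $\zeta$, by the choice of $R_0$. So $|\zeta_j|<R_0$ and $F_j'=0$.

*The first sphere.* Suppose $H_1/\mu^\theta\to\infty$. Statements 2 and 4 give $F_1^0<0$. Then $t_1=\mu^{4n}$, which is incompatible with $H_1\ge\mu^\theta$. So $H_1\le C\mu^\theta$.

Consequently $t_1<\mu^{\theta/n}$ and $F_1^0\le0$. By (6.1) and statement 2, $m_{\rm in}>0$. Thus $H_1\ge c\mathcal N\ge c\mu^{2d}$, which excludes $t_1=\mu^{4n}$. Hence $F_1^0=0$, and so $\mathbf c_1=0$.

*The later spheres.* Let $j\ge2$, and assume the conclusions for all smaller indices. Then $\mu_j^{2d}=o(H_{j-1})$, so $m_W=0$ by statement 3.

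If $t_j=\mu^{\theta/n}$, then $H_j/H_{j-1}\to\infty$ and $F_j^0<0$. If $t_j=\mu^{4n}$, then $H_j/H_{j-1}\to0$ and $F_j^0>0$. Both contradict the fixed point conditions. Therefore $F_j^0=0$, which gives $\mathbf c_j=0$ and $H_j/H_{j-1}\to1$.

Finally, suppose the proposition fails along the sequence, and let $j$ be the first index at which it fails. We have just shown that $\mathbf c_j=0$. If $j\le n$, applying the previous paragraph at most $n$ times gives $H_j/H_1\to1$. If $j>n$, it gives $H_n/H_1\to1$, and
$$\ell_n^2\le t_1\cdots t_n\le CH_1^{2n/(n-2k)}=o(H_1).$$
Lemma 7.1 with $i=n$ again gives $H_j/H_1\to1$. So there is no failure at $j$, a contradiction. ∎

## 8. Proof of the theorems

### Existence

Fix a small $\mu$, take the configurations of Proposition 7.2, and let $N\to\infty$. The metrics satisfy $S=1$ on $\{r\ge2\mu_N\}$. Because $t_j\ge\mu^{4n}$, Proposition 3.2 and (3.7) give
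$$c(\mu)\le re^w\le C$$
on this set. By (L), a subsequence converges in $C^\infty_{\rm loc}(M\setminus\Lambda)$ to an admissible metric $g_\mu=e^{2u}r^{-2}g$ with $S=1$ and $u$ bounded. This metric is complete. In Case II, $g_\mu\to g_0$ locally smoothly, because Proposition 3.2 is uniform in $N$.

We have $e^u\ge c$ at the limiting radii $\mu_j$, and $e^u\le C\mu^{\theta/(2n)}$ at the limiting radii $\ell_j$. For fixed $\mu$, both kinds of radii occur with bounded gaps in $t=-\log r$. So no sequence of translates of $u$ converges to a constant. Once the ends are known to be Delaunay, their necksizes tend to $0$ with $\mu$.

### The ends are Delaunay

The argument is in the spirit of [KMPS, HLT]. Let $g_{\rm cyl}=dt^2+g_{\mathbb S^{n-1}}$ and $\mathcal S(u)=S(e^{2u}g_{\rm cyl})-1$. By (L), all derivatives of $u$ are bounded. So $\mathcal S(u)=O(e^{-2t})$, with derivatives.

By (R), every limit $u_0$ of translates of $u$ is radial. Admissibility gives $|\dot u_0|<1$. The radial equation has the first integral
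$$\mathcal H=e^{(n-2k)u}(1-\dot u^2)^k-e^{nu}.$$
Its bounded nonconstant admissible solutions are periodic, with one orbit for each value of $\mathcal H$ that occurs [CHY].

*A bounded solution of $\mathcal S'(u_0)\varphi=0$ on the cylinder with zero spherical means vanishes.* Translations of $\mathbb R^n$ and their inversions show that $e^{\pm t}(1\pm\dot u_0)$ solve the equation for the first spherical mode. Their sum is a positive supersolution for every nonzero mode, and it tends to $\infty$ at both ends. The maximum principle shows that each mode of $\varphi$ is zero.

Now let $\bar u(t)$ be the spherical mean of $u$, and put $\varphi=u-\bar u$. Let $a(t)$ be the $C^{2,1/2}$ norm of $\varphi$ on $[t-1,t+1]\times\mathbb S^{n-1}$. Then $a(t)\to0$. The operator $\mathcal S'(\bar u)$ commutes with rotations. Separating the mean in the Taylor expansion of $\mathcal S(\bar u+\varphi)$ gives, in $C^{0,1/2}$,
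$$\mathcal S'(\bar u)\varphi=O(a^2+e^{-2t}),\qquad\mathcal S(\bar u)=O(a^2+e^{-2t}).\tag{8.1}$$

We claim that there is $T$ such that
$$a(t)\le\tfrac12\sup_{|t'-t|\le T}a(t')+Te^{-2t}\qquad\text{for all }t\ge2T.$$
Otherwise the inequality fails at points $t_i$ with $T=i\to\infty$. The functions $\varphi(t_i+\cdot)/a(t_i)$ then subconverge to a bounded solution of $\mathcal S'(u_0)\varphi=0$ with zero means. By (8.1) and Schauder estimates this limit is nonzero, which is impossible.

Iterating the inequality shows that $a$ decays exponentially. By (8.1), $\bar u$ solves the radial equation up to an exponentially small error. So $\mathcal H(\bar u,\dot{\bar u})$ converges exponentially, and $(\bar u,\dot{\bar u})$ approaches a single periodic orbit.

Near that orbit use coordinates $(\mathcal H,\vartheta)$, with $\vartheta\in\mathbb R/\mathbb Z$, in which the unperturbed flow is $\dot\vartheta=1/\text{period}(\mathcal H)$. Along $\bar u$, the derivative $\dot\vartheta$ converges exponentially to a constant. Hence $\bar u-u_0$ decays exponentially for a suitable Delaunay solution $u_0$. The derivatives of $u-u_0$ decay by interpolation.

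This proves Theorem 2 and the implication (b)⇒(a) of Theorem 1.

### Necessity

Let $g_v$ be as in (a). By (R), $(M,[g],\Lambda)$ is not the round sphere with one point.

On a small closed ball around each $p$, choose a smooth admissible function $v_1$. This is possible because the Hessian of $v_1$ at $p$ can be prescribed. Let $\mathsf m(a,b)$ be a smooth, positive, concave, nondecreasing function on $(0,\infty)^2$, homogeneous of degree one, which equals $\min(a,b)$ unless $\frac12\le a/b\le2$.

For large $\lambda$, the function $\mathsf m(v,\lambda v_1)$ equals $v$ near the boundary of the ball. It equals $\lambda v_1$ near $p$, because $v\to\infty$ there. By concavity, at each point it is touched from above by a nontrivial nonnegative combination of $v$ and $v_1$. Such a combination is admissible by Lemma 2.1, so $\mathsf m(v,\lambda v_1)$ is admissible too. Replacing $v$ by this function in each ball gives a smooth admissible metric in $[g]$. This proves (a)⇒(b). ∎

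## References

- [BKN] S. Bando, A. Kasue, H. Nakajima, *On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth*, Invent. Math. 97 (1989).
- [Be] A. Besse, *Einstein Manifolds*, Springer, 1987.
- [Br] S. Brendle, *Convergence of the Yamabe flow in dimension 6 and higher*, Invent. Math. 170 (2007).
- [BW] S. Brendle, Y. Wang, *A dimension descent scheme for the positive mass theorem in arbitrary dimension*, arXiv:2604.08473.
- [By] A. Byde, *Gluing theorems for constant scalar curvature manifolds*, Indiana Univ. Math. J. 52 (2003).
- [CGH] D. Calderbank, P. Gauduchon, M. Herzlich, *Refined Kato inequalities and conformal weights in Riemannian geometry*, J. Funct. Anal. 173 (2000).
- [CHY] S.-Y. A. Chang, Z.-C. Han, P. Yang, *Classification of singular radial solutions to the σ_k Yamabe equation on annular domains*, J. Differential Equations 216 (2005).
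- [Ch] S.-Y. S. Chen, *Local estimates for some fully nonlinear elliptic equations*, Int. Math. Res. Not. (2005); arXiv:math/0510652.
- [CM] H. Chen, L. Ma, *Complete conformal metrics of constant positive scalar curvature with prescribed isolated singularities*, arXiv:2610.31058.
- [DL] B. Deng, H. Lu, *Green function asymptotics for the σ₂-Yamabe problem*, arXiv:2608.17403.
- [EG] M. F. Espinal, M. d. M. González, *A gluing construction of singular solutions for a fully non-linear equation in conformal geometry*, arXiv:2404.05965.
- [HJWXZ] Z.-C. Han, Q. Jiang, H.-Y. Wang, J. Xiong, L. Zhang, *Isolated singularities of solutions to the Yamabe equation in higher dimensions II*, arXiv:2610.24703.
- [HLT] Z.-C. Han, Y. Y. Li, E. Teixeira, *Asymptotic behavior of solutions to the σ_k-Yamabe equation near isolated singularities*, Invent. Math. 182 (2010).
- [HV] E. Hebey, M. Vaugon, *Le problème de Yamabe équivariant*, Bull. Sci. Math. 117 (1993).
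- [KMPS] N. Korevaar, R. Mazzeo, F. Pacard, R. Schoen, *Refined asymptotics for constant scalar curvature metrics with isolated singularities*, Invent. Math. 135 (1999).
- [Kö] T. König, *Classification and non-degeneracy of Delaunay-type solutions to the polyharmonic Yamabe equation*, arXiv:2612.02331.
- [KWW] M. Khuri, J. Wang, J. Wang, *Riemannian positive mass theorem in all dimensions in the presence of low-codimension singularities*, arXiv:2606.23529.
- [Li] Y. Y. Li, *Conformally invariant fully nonlinear elliptic equations and isolated singularities*, J. Funct. Anal. 233 (2006).
- [LL] A. Li, Y. Y. Li, *On some conformally invariant fully nonlinear equations*, Comm. Pure Appl. Math. 56 (2003).
- [LN] Y. Y. Li, L. Nguyen, *Existence and uniqueness of Green's functions to nonlinear Yamabe problems*, arXiv:2001.00993.
- [LP] J. Lee, T. Parker, *The Yamabe problem*, Bull. Amer. Math. Soc. 17 (1987).
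- [MN] L. Mazzieri, C. B. Ndiaye, *Existence of solutions for the singular σ_k-Yamabe problem*, preprint, as quoted in [SS2].
- [MP] R. Mazzeo, F. Pacard, *Constant scalar curvature metrics with isolated singularities*, Duke Math. J. 99 (1999).
- [MS] L. Mazzieri, A. Segatti, *Constant σ_k-curvature metrics with Delaunay type ends*, Adv. Math. 229 (2012).
- [Sc] R. Schoen, *The existence of weak solutions with prescribed singular behavior for a conformally invariant scalar equation*, Comm. Pure Appl. Math. 41 (1988).
- [SS1] A. Silva Santos, *A construction of constant scalar curvature manifolds with Delaunay-type ends*, Ann. Henri Poincaré 10 (2010).
- [SS2] A. Silva Santos, *Solutions to the singular σ₂-Yamabe problem with isolated singularities*, arXiv:1507.00053.
- [St] G. Stampacchia, *Le problème de Dirichlet pour les équations elliptiques du second ordre à coefficients discontinus*, Ann. Inst. Fourier 15 (1965).
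- [SY] R. Schoen, S.-T. Yau, *Positive scalar curvature and minimal hypersurface singularities*, Surveys in Differential Geometry 24.
- [V] J. Viaclovsky, *Conformal geometry, contact geometry, and the calculus of variations*, Duke Math. J. 101 (2000).
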